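\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[width=160mm,top=27mm,bottom=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\F}{\mathcal F}
\newcommand{\Sch}{\mathcal S}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\Err}{\mathcal R}
\newcommand{\pt}{\partial}
\newcommand{\ld}{\lambda}
\newcommand{\e}{\mathsf e}
\newcommand{\bu}{\mathbf u}
\newcommand{\bo}{\mathbf o}
\newcommand{\ba}{\mathbf a}
\newcommand{\bj}{\mathbf j}
\newcommand{\bh}{\mathbf h}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Finite time blow-up for the vector and scalar Zakharov systems\\ on $\R^d$, $d\geq3$}
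\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Zakharov system
\[
i\pt_tE+\Delta E=nE,\qquad \pt_t^2n-\Delta n=\Delta|E|^2\qquad\text{on }\R^d,
\]
together with its vector and electrostatic versions. For each of the three systems, every $d\ge3$ and every positive mass, we construct a solution with data in $H^\infty$ which blows up in finite time. The solution is a spherical shell with the profile of a one-dimensional soliton. It contracts at $1/\sqrt5$ times the speed of sound and carries all of its mass to one point. In particular, the collapse of Langmuir waves predicted by Zakharov in 1972 does occur in his original three-dimensional model. The proof treats a neighbourhood of the shell as a waveguide with a single Euclidean direction.
\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns the formation of singularities for the Zakharov system
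\begin{gather}
i\pt_tE+\Delta E=nE,\label{zs}\\
\pt_tn+\dv V=0,\qquad \pt_tV+\nabla(n+|E|^2)=0\label{sound}
\end{gather}
on $\R^d$. Here $E$ is the envelope of the electric field in a plasma, $n$ is the fluctuation of the ion density and $V$ is the ion velocity. In the \emph{scalar} system $E$ is complex-valued. This is a simplification of the physical models, in which $E$ takes values in $\C^d$ and \eqref{zs} is replaced by the \emph{vector} equation
\begin{equation}\label{zv}
i\pt_tE+\nabla\dv E+\alpha(\Delta E-\nabla\dv E)=nE,\qquad\alpha>0,
\end{equation}
or by its \emph{electrostatic} limit
\begin{equation}\label{ze}
\dv(i\pt_tE+\Delta E-nE)=0,\qquad E\text{ a gradient}.
\end{equation}
Zakharov \cite{Z} derived \eqref{ze}, \eqref{sound} and predicted that in three dimensions solutions collapse in finite time. The physical background and the numerical evidence are described in \cite{SS}.

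The local theory is well developed, see Ozawa and Tsutsumi \cite{OT}, Bourgain and Colliander \cite{BC}, Ginibre, Tsutsumi and Velo \cite{GTV}, and Candy, Herr and Nakanishi \cite{CHN}. Radial solutions below the ground state in three dimensions were studied by Guo, Nakanishi and Wang \cite{GNW}.

The results on singularities that we know of concern the scalar system. For $d=2$, Glangetas and Merle \cite{GM} constructed self-similar blow-up solutions. Merle \cite{Me96} showed that for $d=2,3$ radial solutions of negative energy blow up in finite \emph{or infinite} time. Masselin \cite{Ma} and Colliander, Czubak and Sulem \cite{CCS} bounded from below the rate of a possible blow-up for $d=3$. In the energy-critical dimension $d=4$, Krieger and Schmid \cite{KS} constructed finite time blow-up by concentrating the static solution. Dimensions two and four are those in which the cubic nonlinear Schr\"odinger equation (NLS) is critical, and both constructions use this.

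Our approach resembles the work of Luo \cite{Luo} on the focusing cubic NLS on $\R^2\times\mathbb T$ (see also \cite{CGHY}). Like the Zakharov system, that problem has no scaling symmetry. Luo's idea is to let only the Euclidean directions scale. The energy is measured against the ground state of the lower-dimensional Euclidean problem, and the virial identity is taken in the Euclidean directions alone. In \cite{Luo} this leads to scattering. Our blow-up construction can be viewed similarly, by reading $(0,\infty)\times\Sp$ as a waveguide with one Euclidean direction.

Let us explain the mechanism. The system conserves
\[
\text{Mass: }\int|E|^2\,dx,\qquad\text{Energy: }\int|\nabla E|^2+n|E|^2+\tfrac12(n^2+|V|^2)\,dx.
\]
Let $Q(y)=\sqrt2\,\mathrm{sech}\,y$ be the one-dimensional ground state, so that
\[
Q''-Q+Q^3=0,\qquad\int Q^2=4,\qquad\int Q'^2=\tfrac43,\qquad\int Q^4=\tfrac{16}3.
\]
A planar soliton of speed $c\in(-1,1)$ and width $\ld$ has $n=-\ld^{-2}Q^2$, $V=cn$ and $|E|^2=-(1-c^2)n$. Per unit area, its mass is $4(1-c^2)\ld^{-1}$ and its energy is $\frac43(5c^2-1)\ld^{-3}+O(\ld^{-1})$. Wrap it around a sphere of radius $R\to0$. Conservation of mass gives $\ld\sim R^{d-1}$, so the shell becomes thin relative to its radius precisely when $d\geq3$. Conservation of energy then forces $c^2\to1/5$. The picture of a converging layer of solitons comes from the physics literature \cite{Z,DZR}, and we claim no novelty for this formal computation.

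\subsection{Main results}
We place the singularity at $t=0$ and work with $t>0$. Given $M>0$, put
\begin{equation}\label{const}
v=\frac1{\sqrt5},\qquad\beta=\sqrt{1-v^2},\qquad\ld(t)=\ld_0t^{d-1},\qquad\ld_0=\frac{4\beta^2v^{d-1}|\Sp|}{M}.
\end{equation}
Write $r=|x|$, and fix either $\e=1$ or $\e=x/r$. We call $(E,n,V)$ \emph{symmetric} if $E$ is a complex radial function times $\e$, $n$ is real and radial, and $V$ is a real radial function times $x/r$. For $\e=x/r$, equation \eqref{zs} is read componentwise.

\begin{theorem}[Collapsing shells]\label{main}
Let $d\geq3$, $M>0$ and $\e\in\{1,x/r\}$. There are $T>0$, smooth real functions $R,\Theta$ on $(0,T]$, and a symmetric solution $(E,n,V)\in C^\infty((0,T];H^\infty(\R^d))$ of \eqref{zs}, \eqref{sound} of mass $M$, with the following behaviour as $t\downarrow0$. We have $R/t\to v$, $\dot R\to v$ and $\ld^2\dot\Theta\to1$. With $y=(r-R(t))/\ld(t)$,
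\begin{equation}\label{profile}
\|\ld e^{-i\Theta}E-\beta Q(y)\e\|_\infty+\|\ld^2n+Q^2(y)\|_\infty+\big\|\ld^2V+vQ^2(y)\tfrac xr\big\|_\infty\to0.
\end{equation}
Moreover,
\begin{equation}\label{rates}
|E|^2\rightharpoonup M\delta_0,\qquad\ld^2\|\nabla E\|_2^2\to\tfrac13M,\qquad\ld^2\|n\|_2^2\to\tfrac53M.
\end{equation}
\end{theorem}

\begin{theorem}[Finite time blow-up]\label{blow}
Let $d\geq3$ and $M>0$. Couple \eqref{sound} with the scalar equation \eqref{zs}, with the vector equation \eqref{zv} for any $\alpha>0$, or with the electrostatic equation \eqref{ze}. In each case there are $T<\infty$ and a solution in $C^\infty([0,T);H^\infty)$ of mass $M$ such that, as $t\uparrow T$,
\[
\|\nabla E(t)\|_2\sim\|n(t)\|_2\sim\|E(t)\|_\infty\sim(T-t)^{-(d-1)},\qquad|E(t)|^2\rightharpoonup M\delta_0.
\]
\end{theorem}

\begin{proof}
Take $(\bar E,n,-V)(T-t)$, with $(E,n,V)$ from Theorem \ref{main}. The choice $\e=1$ gives the scalar case. For $\e=x/r$ the field $E$ is a gradient. Hence $\Delta E=\nabla\dv E$, and \eqref{zs} implies both \eqref{zv} and \eqref{ze}.
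\end{proof}

\begin{remark}
We compare Theorem \ref{blow} with earlier work.
\begin{itemize}
\item[(i)] We are not aware of an earlier proof of finite time blow-up for the electrostatic system, for the vector system with $\alpha\neq1$, or for the scalar system with $d=3$ or $d\geq5$. For $d=4$ the mechanism differs from that of \cite{KS}.
\item[(ii)] The closest results in spirit are the collapsing rings for the NLS of Merle, Rapha\"el and Szeftel \cite{MRS} and of Holmer, Perelman and Roudenko \cite{HPR}. We follow their plan: build an approximate solution of high order, then integrate from the singular time, as in \cite{Me90}. The NLS rings have unbounded speed, so they do not approximate solutions of the Zakharov system. Our shell moves at a fixed fraction of the sound speed and emits sound, which must be kept smooth at the centre and across the cone $r=t$.
\item[(iii)] The combination of the energy with a localized virial term is due to Rapha\"el and Szeftel \cite{RS}. On the line our functional reduces to the one behind the orbital stability of Zakharov solitons \cite{Wu}. The loss of a derivative in \eqref{zs} is avoided by the device of \cite{OT}.
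\item[(iv)] We make no claim of stability. Nor do we decide whether all the negative energy solutions in \cite{Me96} blow up in finite time.
\end{itemize}
\end{remark}

\subsection{Notation and definitions}
Implicit constants may depend on $d$, $M$ and the number of derivatives involved, but never on time. We write $\|\cdot\|_p$ for the $L^p$ norm, $\langle f,g\rangle=\re\int f\bar g$ and $H^\infty=\bigcap_kH^k$. For vectors, $\bar\psi\varphi$ is the Hermitian product. In radial formulas we identify a symmetric field with its scalar profile. A quantity is $O(t^\infty)$ if it is $O(t^K)$ for every $K$.

Let $\Sch$ be the Schwartz space on $\R_y$. Let $\mathcal O$ be the space of smooth functions of $y$ all of whose derivatives grow at most polynomially. Put
\[
L_+=-\pt_y^2+1-3Q^2,\qquad L_-=-\pt_y^2+1-Q^2.
\]
We use the following classical facts \cite{We85,We86}. The kernels of $L_+$ and $L_-$ are spanned by $Q'$ and $Q$ respectively. Each operator is a bijection of the Schwartz functions orthogonal to its kernel. Furthermore $L_+(Q+yQ')=-2Q$, and for real $a_1,a_2\in H^1(\R)$,
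\begin{equation}\label{wein}
\langle L_+a_1,a_1\rangle\gtrsim\|a_1\|_{H^1}^2\ \text{ if }a_1\perp Q,Q',\qquad
\langle L_-a_2,a_2\rangle\gtrsim\|a_2\|_{H^1}^2\ \text{ if }a_2\perp Q.
\end{equation}

\section{Approximate solutions from the shell system}

\subsection{The shell system}
We rescale the radial variable only. With $r=R(t)+\ld y$, set
\[
E=e^{i\Theta}\frac\beta\ld\Big(\frac{vt}r\Big)^{\frac{d-1}2}A(t,y)\,\e,\qquad n=\frac{N(t,y)}{\ld^2},\qquad V=\frac{W(t,y)}{\ld^2}\frac xr.
\]
We use the abbreviations
\[
c=\dot R,\quad\kappa=\frac1{1-c^2},\quad\mu=\ld^2\dot\Theta,\quad P=\beta^2\Big(\frac{vt}r\Big)^{d-1}|A|^2,\quad D=\ld\pt_t-\dot\ld(2+y\pt_y).
\]
Conjugation by $r^{(d-1)/2}$ turns $\Delta$ into $\pt_r^2-c_0r^{-2}$. Here $c_0=\frac{(d-1)(d-3)}4$ if $\e=1$, and $c_0$ is larger by $d-1$ if $\e=x/r$. In both cases $c_0\geq0$. Thus \eqref{zs}, \eqref{sound} become the \emph{shell system}
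\begin{gather}
\G:=A_{yy}-\mu A-NA-i\ld cA_y+i\ld^2A_t-i\ld\dot\ld\big(\tfrac12A+yA_y\big)-c_0\frac{\ld^2}{r^2}A=0,\label{S}\\
W_y-cN_y+DN+(d-1)\frac\ld rW=0,\qquad N_y-cW_y+DW+P_y=0.\label{W}
\end{gather}

We first solve it in formal series. Put $q=d-2\geq1$ and $\theta=t\pt_t$. For a vector space $Y$, let $\F^k(Y)$, or just $\F^k$, consist of the formal series
\[
\sum_{j\geq k}t^jp_j(\log t),\qquad p_j\text{ a polynomial with coefficients in }Y.
\]
A smooth function evaluated at a constant plus an element of $\F^1$ stands for its Taylor series. We look for
\[
R=t(v+z),\quad z\in\F^q(\R),\qquad\text{so that}\qquad c=v+(\theta+1)z,\quad r/t=v+z+\ld_0t^qy.
\]

A map between sets of formal series \emph{has order $k$} if its values lie in $\F^k$, and if changing its arguments by elements of $\F^j$ changes its value by an element of $\F^{j+k}$. Orders add under multiplication. The operator $D$ and multiplication by $\ld/r$ raise the order by $q$. On arguments in $\F^q$, an expression which is at least quadratic has order $q$. We shall use the following principle.
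\begin{quote}
(FP) If $\Psi(u,z)$ has order $q$ for $u,z\in\F^q$, then $u=\Psi(u,z)$ has a unique solution $u\in\F^q$, and the map $z\mapsto u$ has order $q$.
\end{quote}
Indeed, each step of the iteration fixes $q$ more powers of $t$, and all iterates starting from $0$ have order $q$ in $z$.

\subsection{Sound waves with a prescribed jump}
A \emph{free wave} is a radial solution $(n,V)$ of \eqref{sound} with $E=0$. Let $\Omega^-=\{|x|<t\}$ and $\Omega^+=\{x\neq0,\ t\geq0\}$. Both sets contain the cone $r=vt$, $t>0$. The first contains the centre, and the second contains the cone $r=t$.

\begin{lemma}[Transmission problem]\label{jump}
Let $j\in\mathbb Z$ and let $p$ be an $\R^2$-valued polynomial. There are real free waves $\mathbf w^\pm$, smooth on $\Omega^\pm$ and linear in $p$, which are annihilated by a power of $t\pt_t+r\pt_r-j$ and satisfy
\[
(\mathbf w^+-\mathbf w^-)(t,vt)=t^jp(\log t).
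\]
\end{lemma}

\begin{proof}
For $\re\gamma<-d$ define, on $\Omega^-$ and $\Omega^+$ respectively,
\[
\Phi^-_\gamma=\int_{\Sp}(t+x\cdot\sigma)^{\gamma+1}\,d\sigma,\qquad
\Phi^+_\gamma=\int_1^\infty(t+r\sigma)^{\gamma+1}(\sigma^2-1)^{\frac{d-3}2}\,d\sigma.
\]
Both solve the wave equation. For $\Phi^+_\gamma$ this follows from
\[
(\sigma^2-1)^{\frac{d-3}2}(\pt_t^2-\Delta)f(t+r\sigma)=-r^{-1}\pt_\sigma\big[(\sigma^2-1)^{\frac{d-1}2}f'(t+r\sigma)\big].
\]
The family $\Phi_\gamma^-$ is entire in $\gamma$. The family $\Phi^+_\gamma$ extends meromorphically to $\C$ with values in $C^\infty(\Omega^+)$. To see this on a compact subset of $\Omega^+$, expand the integrand for large $\sigma$ in the convergent series of powers $\sigma^{\gamma+d-2-k}$, $k\geq0$, and integrate termwise. Hence $\mathbf w^\pm_\gamma=(-\pt_t\Phi^\pm_\gamma,\pt_r\Phi^\pm_\gamma)$ are meromorphic families of free waves, homogeneous of degree $\gamma$.

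For real $\gamma<-d$ the two vectors $\mathbf w_\gamma^\pm(1,v)$ are linearly independent. Otherwise a nontrivial combination $\Phi$ of $\Phi^\pm_\gamma$ has zero gradient at $(1,v)$, and then $\Phi(1,v)=0$ by Euler's relation. The function $\Phi(1,\cdot)$ solves a linear second order ODE with leading coefficient $1-r^2$, which is regular on $(0,1)$. So it vanishes on $(0,1)$. This is impossible, because as $r\to0$ we have $\Phi^+_\gamma(1,r)\to\infty$ and $\Phi^-_\gamma(1,r)\to|\Sp|$.

Given $\mathbf c\in\R^2$, Cramer's rule now yields meromorphic functions $k^\pm(\gamma)$, real on the real axis, such that $k^+\mathbf w_\gamma^+-k^-\mathbf w_\gamma^-=t^\gamma\mathbf c$ on $r=vt$. The waves
\[
\mathbf w^\pm=l!\operatorname*{Res}_{\gamma=j}\,(\gamma-j)^{-l-1}k^\pm(\gamma)\mathbf w^\pm_\gamma
\]
have the jump $t^j(\log t)^l\mathbf c$. The operator $t\pt_t+r\pt_r-j$ multiplies the function under the residue by $\gamma-j$, so some power of it annihilates $\mathbf w^\pm$. We extend by linearity in $p$.
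\end{proof}

For $t>0$ these waves are finite sums of terms $t^j(\log t)^lf(x/t)$ with smooth $f$. The wave $\mathbf w^+$ is also a finite sum of terms $r^j(\log r)^lg(t/r)$, with $g$ smooth on $[0,\infty)$.

Given $\bj\in\F^k(\R^2)$, apply Lemma \ref{jump} to each term of $\ld^{-2}\bj$, and call the resulting formal free waves $\ld^{-2}\bo^\pm$. After the substitution $r/t=v+z+\ld_0t^qy$, the pairs $\bo^\pm$ solve \eqref{W} with $P=0$, and
\begin{equation}\label{oj}
\bo^\pm\in\F^k(\mathcal O^2),\qquad\bo^+-\bo^--\bj\in\F^{k+q}(\mathcal O^2).
\end{equation}

\subsection{Existence of a formal solution}
Fix a smooth function $\chi(y)$ which equals $0$ for $y\leq-1$ and $1$ for $y\geq1$.

\begin{proposition}[Formal solution]\label{formal}
There are real $z\in\F^q$ and $\mu\in1+\F^q$, a complex $A\in Q+\F^q(\Sch)$, and real $\ba\in-Q^2(1,v)+\F^q(\Sch^2)$ and $\bj\in\F^q(\R^2)$, such that \eqref{S} and \eqref{W} hold with
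\begin{equation}\label{ansatz}
(N,W)=\ba+\chi\bo^++(1-\chi)\bo^-.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: The sound field.} Let $z\in\F^q$ and $A\in Q+\F^q(\Sch)$ be given. Put $\bh=\ba+\chi\bj$; note that $\bh$ determines $\ba$ and $\bj$. Under \eqref{ansatz}, the equations \eqref{W} read
\begin{equation}\label{heq}
\mathsf C\,\bh_y+\mathcal K_z\bh+(0,P_y)=0,\qquad\mathsf C=\begin{pmatrix}-c&1\\1&-c\end{pmatrix},
\end{equation}
where, with $\ba_2$ the second component of $\ba$,
\[
\mathcal K_z\bh=D\ba+(d-1)\frac\ld r(\ba_2,0)+\chi'\,\mathsf C(\bo^+-\bo^--\bj)-\dot\ld y\chi'(\bo^+-\bo^-).
\]
By \eqref{oj}, the linear operator $\mathcal K_z$ maps $\F^k(\Sch^2\oplus\chi\R^2)$ into $\F^{k+q}(\Sch^2)$. Since $\pt_y$ is a bijection from $\Sch\oplus\chi\R$ onto $\Sch$, equation \eqref{heq} is equivalent to
\[
\bh=-\kappa P\,(1,c)+\bh_1,\qquad\bh_1=-\mathsf C^{-1}\int_{-\infty}^y\mathcal K_z\bh.
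\]
Iteration gives a unique solution $\bh\in\F^0$. We have $\bh_1\in\F^q$. As $P$ has Schwartz coefficients, $\bj$ is the value of $\bh_1$ at $y=+\infty$, so $\bj\in\F^q$.

Now change $(z,A)$ by elements of $\F^j$. For frozen $\bh$, the expression defining $\bh_1$ changes by an element of $\F^{j+q}$; for the terms containing $\bo^\pm$ this uses $\bj\in\F^q$. Hence $\bh$ changes by an element of $\F^j$, and then $\bh_1$ changes by an element of $\F^{j+q}$. So $\bh_1$, $\bj$ and $\bo^\pm$ have order $q$, and
\begin{equation}\label{NW}
(N,W)=-\kappa P\,(1,c)+\big(\text{a map of order $q$ in }(z,A)\big).
\end{equation}

\emph{Step 2: The profile.} Let $z\in\F^q$ be given, and set
\[
\eta=\kappa\beta^2(vt/R)^{d-1}\in1+\F^q,\qquad A_*=\eta^{1/2}Q(\eta y).
\]
Then $\pt_y^2A_*-\eta^2A_*+\eta A_*^3=0$ and $\int A_*^2=4$. By \eqref{NW},
\[
\G=A_{yy}-\mu A+\eta|A|^2A+\big(\text{a map of order $q$ in }(z,A)\big),
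\]
and all terms have Schwartz coefficients. We solve the relaxed problem
\begin{equation}\label{relax}
\G=\nu_1Q'+i\nu_2Q,\qquad\int|A|^2\,dy=4.
\end{equation}
Write $A=A_*+B_1+iB_2$ and $\mu=\eta^2+\mu_1$. The real unknowns $B_1\perp Q'$, $B_2\perp Q$, $\mu_1$, $\nu_1$, $\nu_2$ are sought in $\F^q$. Then \eqref{relax} says that the triple
\begin{equation}\label{triple}
\Big(L_+B_1+\mu_1Q+\nu_1Q',\quad L_-B_2+\nu_2Q,\quad\int QB_1\Big)
\end{equation}
equals a map of order $q$ plus terms which are at least quadratic in $(\eta-1,B_1,B_2,\mu_1)$.

The linear map \eqref{triple} is a bijection onto $\Sch\times\Sch\times\R$. Indeed, the solvability conditions for $L_\pm$ determine $\nu_1$ and $\nu_2$, and then $B_2$. The function $B_1$ is a known function plus $\frac12\mu_1(Q+yQ')$. Finally, the last component determines $\mu_1$, because $\int Q(Q+yQ')=2$. By (FP), problem \eqref{relax} has a solution, and $A-A_*$ has order $q$ in $z$.

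\emph{Step 3: The motion of the shell.} Since $\int|A|^2=4$,
\begin{equation}\label{massid}
\im\int\G\bar A\,dy=\tfrac12\ld^2\pt_t\int|A|^2\,dy=0.
\end{equation}
We shall choose $z$ so that also
\begin{equation}\label{force}
\re\int\G\bar A_y\,dy=0.
\end{equation}
By \eqref{relax}, equations \eqref{force} and \eqref{massid} form a homogeneous linear system for $(\nu_1,\nu_2)$ with matrix in $\operatorname{diag}(\frac43,4)+\F^q$. They therefore imply $\nu_1=\nu_2=0$, which will finish the proof.

Let $\equiv$ denote equality modulo maps of order $2q$ in $z$. The terms $A_{yy}$, $\mu A$ and $i\ld cA_y$ do not contribute to \eqref{force}, so
\[
\re\int\G\bar A_y\equiv\frac12\int N_y|A|^2=\frac1{2\beta^2}\Big(\frac R{vt}\Big)^{d-1}\mathcal J,\qquad\mathcal J:=\int N_yP\Big(\frac rR\Big)^{d-1}dy.
\]
From \eqref{W} we get $\kappa^{-1}N_y=-P_y-DW-cDN-(d-1)c\ld W/r$. Integrating the first term by parts gives
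\[
\frac{\mathcal J}\kappa=\int\Big[\frac{(d-1)\ld}{2r}P-DW-cDN-(d-1)c\frac\ld rW\Big]P\Big(\frac rR\Big)^{d-1}dy.
\]
Every term contains $D$ or $\ld/r$. By \eqref{NW} and Step 2, modulo order $2q$ we may replace $r$ by $R$, $P$ by $P_*=\kappa^{-1}\eta^2Q^2(\eta y)$, and $(N,W)$ by $-\kappa P_*(1,c)$.

Put $I=\int P_*^2=\frac{16}3\kappa^{-2}\eta^3$. Since $\ld^{-3}I$ is a constant multiple of $\kappa R^{-3(d-1)}$,
\[
\int P_*DP_*=\tfrac12\ld\dot I-\tfrac32\dot\ld I=\tfrac12\ld I\Big(\frac{\dot\kappa}\kappa-\frac{3(d-1)c}R\Big).
\]
Using $\dot\kappa=2c\dot c\kappa^2$, we obtain
\[
\frac{\mathcal J}\kappa\equiv\ld I\Big[\frac{d-1}{2R}+\pt_t(c\kappa)+c\dot\kappa+c\kappa\Big(\frac{\dot\kappa}\kappa-\frac{3(d-1)c}R\Big)+\frac{(d-1)c^2\kappa}R\Big]=\ld_0t^qI\kappa\,\mathcal B(z),
\]
where
\[
\mathcal B(z)=\frac{1+5c^2}{1-c^2}\,\theta c+\frac{d-1}{2(v+z)}(1-5c^2).
\]
Because $v^2=1/5$, we have $\mathcal B(0)=0$, and the linear part of $\mathcal B$ is $\frac52\theta(\theta+1)z-5(d-1)(\theta+1)z$. The factors $I$, $\kappa$ and $R/vt$ are nonzero constants modulo $\F^q$, and their inverses have order $0$. Dividing by them and by $t^q$, we see that \eqref{force} has the form
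\[
(\theta+1)(\theta-2d+2)z=\Psi(z),\qquad\Psi\text{ of order }q.
\]
A nonzero polynomial in $\theta$ maps each space $t^j\R[\log t]$ onto itself. We fix a right inverse on each of these spaces and apply (FP).
\end{proof}

\subsection{Summation of the formal solution}
Choose $\zeta_0\in C_c^\infty((\frac13,\frac23))$ equal to $1$ near $v$, and $\zeta\in C^\infty_c((\frac14,\frac34);[0,1])$ equal to $1$ on $[\frac13,\frac23]$.

\begin{proposition}[Approximate solution]\label{approx}
There are $t_0\in(0,\frac12)$, smooth real functions $R,\omega$ on $(0,t_0]$, and a symmetric triple $(\psi,n_*,V_*)\in C^\infty((0,t_0];H^\infty)$ with the following properties. Put
\[
H=-\Delta+\omega+n_*,\qquad b=\dot R\,\zeta(r/t)\,\frac xr,\qquad\T=\pt_t+b\cdot\nabla.
\]
\begin{itemize}
\item[(i)] The triple solves \eqref{sound} exactly. The error $\Err:=i\psi_t-H\psi$ and its time derivatives are $O(t^\infty)$ in every $H^k$. In each $H^k$, each time derivative of the triple is bounded by a power of $1/t$.
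\item[(ii)] As $t\downarrow0$ we have $R/t\to v$, $\dot R\to v$ and $\ld^2\omega\to1$. Also $|\ddot R|+\ld^2|\dot\omega|\lesssim1/t$.
\item[(iii)] We have $\psi=\beta\ld^{-1}(vt/r)^{(d-1)/2}\tilde A(t,y)\e$, with $\tilde A\to Q$ in $\Sch$, and $\|\psi\|_2^2\to M$. The limits \eqref{profile} and \eqref{rates} hold with $(\psi,n_*,V_*)$ in place of $(e^{-i\Theta}E,n,V)$. Moreover $\ld^3\pt_tn_*\to v(Q^2)'(y)$, uniformly for bounded $y$.
\item[(iv)] For $p\in\{2,\infty\}$,
\begin{align*}
\|\psi\|_p+\ld\|\psi_t\|_p+t\|\T\psi\|_p+\ld t\|\T\psi_t\|_p&\lesssim\ld^{2/p-1},\\
\|(n_*,V_*)\|_p+t\|\T(n_*,V_*)\|_p&\lesssim\ld^{2/p-2}.
\end{align*}
\end{itemize}
\end{proposition}

\begin{proof}
We sum the series of Proposition \ref{formal} by Borel's method. Let $\varrho\in C_c^\infty(\R)$ equal $1$ near $0$, and let $\delta_j\to0$ sufficiently fast. In $z$, $\mu$, $A$, $\ba$, and in $\ld^{-2}\bo^-$ on $\{r\leq3t/4\}$, multiply the term of degree $j$ by $\varrho(t/\delta_j)$. In $\ld^{-2}\bo^+$ on $\{r\geq t/4\}$, multiply it by $\varrho(r/\delta_j)$.

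We keep the same letters for the sums. They are smooth, and they have the given series as asymptotic expansions, which may be differentiated termwise. For $A$ and $\ba$ this holds in every seminorm of $\Sch$. For $\ld^{-2}\bo^+$ the expansion is as $r\to0$; this function is smooth up to $t=0$ for $r>0$ and has bounded support.

Define $R=t(v+z)$, $\omega=\ld^{-2}\mu$ and $\tilde A=\zeta_0(r/t)A$. Define $\psi$ as in (iii), and put
\[
(n^\flat,V^\flat)=\ld^{-2}\big[\zeta_0(r/t)\ba+\chi(y)\bo^++(1-\chi(y))\bo^-\big].
\]
For small $t$ the layer $|y|\leq1$ lies in $\{\zeta_0=1\}$. Where $\zeta_0\neq1$ we have $|y|\gtrsim t^{-q}$, so multiplication by $\zeta_0$ does not alter an expansion in $\Sch$.

The error of $(\psi,n^\flat,V^\flat)$ in \eqref{sound} has three parts. The first is $\chi$ times the error of $\ld^{-2}\bo^+$ as a free wave, and is $O(r^\infty)$. The second is $1-\chi$ times the error of $\ld^{-2}\bo^-$, and is $O(t^\infty)$. The third is supported in $t/3\leq r\leq2t/3$. Its expansion in $\Sch$ is $\ld^{-3}$ times the left side of \eqref{heq}, so it is $O(t^\infty)$ too. The same bounds hold for all derivatives. Hence the total error extends to a smooth, compactly supported function on $[0,t_0]\times\R^d$ which vanishes to infinite order at $(0,0)$.

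Solve the linear sound equations with minus this error as source and with zero data at $t=0$. The solution is smooth, radial and compactly supported. Its Taylor coefficients at $(0,0)$ are combinations of those of the source, so they vanish. Thus it is $O(t^\infty)$ on $r\leq t$, with all derivatives. Adding it to $(n^\flat,V^\flat)$ defines $(n_*,V_*)$, and \eqref{sound} now holds exactly.

On the support of $\psi$, the function $\ld^2n_*$ has the expansion $N$, with remainders that grow polynomially in $y$. So \eqref{S} gives $\Err=O(t^\infty)$ with all derivatives. This proves (i). Part (ii) follows from $z,\mu-1\in\F^q$.

For (iii) and (iv), consider first the terms built from $A$ and $\ba$. A Schwartz function of $y$, restricted to $t/3\leq r\leq2t/3$, has $L^p$ norm $O((t^{d-1}\ld)^{1/p})=O(\ld^{2/p})$. In this region
\[
t\T y=-(d-1)y,\qquad t\T(r/t)=\dot R-r/t,\qquad\ld\pt_ty=-\dot R-\dot\ld y.
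\]
So the operators $t\T$ and $\ld\pt_t$ preserve the size of these terms.

Next, since $\bj\in\F^q$, the series $\ld^{-2}\bo^\pm$ begin at degree $q-2(d-1)=-d$. Allowing for logarithms, their sums are $O((t+r)^{-d-1/4})$, with first derivatives $O((t+r)^{-d-5/4})$. Also $t\T\chi(y)=O(1)$. Hence the remaining part of $(n_*,V_*)$, and its image under $t\T$, are
\[
O(t^{-d-1/4})=o(\ld^{-2})\ \text{ in }L^\infty,\qquad O(t^{-d/2-1/4})=o(\ld^{-1})\ \text{ in }L^2,
\]
because $d\geq3$. This gives (iv). It also shows that the limits in (iii) are determined by the leading terms $A=Q$ and $\ba=-Q^2(1,v)$. Their values follow from \eqref{const}.
\end{proof}

\section{Blow-up for the Zakharov system}
Let $\Theta$ be a primitive of $\omega$. The triple
\begin{equation}\label{exact}
(E,n,V)=\big(e^{i\Theta}(\psi+\varphi),\ n_*+m,\ V_*+w\big)
\end{equation}
solves \eqref{zs}, \eqref{sound} if and only if $\bu=(\varphi,m,w)$ solves
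\begin{equation}\label{lin}
i\varphi_t=H\varphi+m\psi+f,\qquad m_t+\dv w=0,\qquad w_t+\nabla(m+2\re\bar\psi\varphi)=g
\end{equation}
with
\begin{equation}\label{nl}
f=m\varphi-\Err,\qquad g=-\nabla|\varphi|^2.
\end{equation}
Since $\Err=O(t^\infty)$, we can afford to lose any fixed power of $t$ in solving \eqref{lin}. The coefficients are as large as $\ld^{-2}$, however, so a direct use of Gronwall's inequality loses far more. We decrease $t_0$ below whenever necessary.

\subsection{The linearized system}
Let $X^k=H^{k+1}\times H^k\times H^k$ and $\Lambda=(1-\Delta)^{-1}$. If $f=g=0$, then $\varphi^\sharp=\varphi+\Lambda(m\psi)$ satisfies
\[
i\varphi^\sharp_t=(1-\Delta)\varphi^\sharp+(\omega+n_*-1)\varphi+i\Lambda(m\psi_t-\psi\dv w).
\]
In the unknowns $(\varphi^\sharp,m,w)$ the system is thus a bounded perturbation of a unitary group on $X^k$, for every $k\geq0$ and locally in $t\in(0,t_0]$. So \eqref{lin} has a propagator $S(t,s)$ on each $X^k$. It preserves symmetry.

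Sources are treated in the same way. If $\bu$ solves \eqref{lin}, then $\bu+(\Lambda f,0,0)$ solves \eqref{lin} with the sources
\begin{equation}\label{nf}
f^\sharp=i\Lambda f_t-(\omega+n_*-1)\Lambda f,\qquad g^\sharp=g+2\nabla\re(\bar\psi\Lambda f).
\end{equation}
These satisfy
\begin{equation}\label{nfb}
\|f^\sharp\|_{H^{k+1}}+\|g^\sharp\|_{H^k}\leq t^{-C_k}[f,g]_k,\qquad[f,g]_k:=\|f\|_{H^{k-1}}+\|f_t\|_{H^{k-1}}+\|g\|_{H^k}.
\end{equation}

\subsection{Variational analysis}
For symmetric $\bu\in H^\infty$ define
\begin{align*}
\|\bu\|_t^2&=\int|\nabla\varphi|^2+\ld^{-2}|\varphi|^2+m^2+|w|^2,\\
F(t,\bu)&=\int|\nabla\varphi|^2+(\omega+n_*)|\varphi|^2+2m\re\bar\psi\varphi+\tfrac12(m^2+|w|^2)-\int b\cdot(\im\bar\varphi\nabla\varphi+mw).
\end{align*}
The last integral is a virial term in the direction normal to the shell. Proposition \ref{approx} gives $|F|\lesssim\|\bu\|_t^2$. Fix a real $\vartheta\in C_c^\infty(\R)$ with $\int QQ'\vartheta\neq0$, and put
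\[
\ell_0(\bu)=\re\int\bar\psi\varphi\,dx,\qquad\ell_1(\bu)=\im\int\bar\psi\varphi\,dx,\qquad\ell_2(\bu)=\int m\,\vartheta(y)\,dx.
\]

\begin{lemma}[Coercivity]\label{coer}
There are $c_1,C_1>0$ such that, for small $t$ and symmetric $\bu$ with $\ell_1(\bu)=\ell_2(\bu)=0$,
\[
F(t,\bu)\geq c_1\|\bu\|_t^2-C_1\ld^{-2}\ell_0(\bu)^2.
\]
\end{lemma}

\begin{proof}
Define functions of $y\in\R$, extended by zero where $r<0$, by
\[
a=a_1+ia_2=\beta^{-1}\ld^{-1/2}|\Sp|^{1/2}r^{\frac{d-1}2}\varphi,\qquad h=\ld^{1/2}|\Sp|^{1/2}r^{\frac{d-1}2}m.
\]
Then $a\in H^1(\R)$, and
\[
\ld^{-2}\|\varphi\|_2^2=\beta^2\|a\|_2^2,\qquad\|\nabla\varphi\|_2^2=\beta^2\|a_y\|_2^2+c_0\|\varphi/r\|_2^2,\qquad\|m\|_2=\|h\|_2.
\]
We have $|\int b\cdot\im\bar\varphi\nabla\varphi|\leq\ld\|\bu\|_t^2$. Also
\[
\tfrac12(m^2+|w|^2)-m\,b\cdot w=\tfrac12|w-mb|^2+\tfrac12(1-|b|^2)m^2,\qquad1-|b|^2\geq\beta^2-o(1).
\]
Since $\ld^2(\omega+n_*)-(1-Q^2)$ and $\ld\psi-\beta Q$ tend to zero uniformly, it follows that
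\begin{equation}\label{Flow}
F\geq\beta^2F_0(a,h)+c_0\|\varphi/r\|_2^2+\tfrac12\|w-mb\|_2^2-o(1)\|\bu\|_t^2,
\end{equation}
where
\[
F_0(a,h)=\langle L_+a_1,a_1\rangle+\langle L_-a_2,a_2\rangle+\tfrac12\|h+2Qa_1\|_2^2.
\]

Suppose first that $\int aQ=\int h\vartheta=0$, and write $a_1=a_1^\perp+\sigma Q'$ with $a_1^\perp\perp Q,Q'$. By \eqref{wein}, $F_0$ controls $\|a_1^\perp\|_{H^1}^2$, $\|a_2\|_{H^1}^2$ and $\|h+2Qa_1\|_2^2$. It also controls $\sigma^2$, because
\[
2\sigma\int QQ'\vartheta=\int(h+2Qa_1)\vartheta-2\int Qa_1^\perp\vartheta.
\]
So $F_0$ is coercive on this subspace. As $F_0$ is a bounded form, for general $(a,h)$ we get
\[
F_0(a,h)\geq c_2\big(\|a\|_{H^1}^2+\|h\|_2^2\big)-C\Big|\int aQ\Big|^2-C\Big|\int h\vartheta\Big|^2
\]
with some $c_2>0$.

Finally, $\ld^{-1}(\ell_0+i\ell_1)$ and $\ld^{-1}\ell_2$ are fixed positive multiples of $\int\overline{\tilde A}a\,dy$ and $\int h\vartheta\,(r/vt)^{(d-1)/2}dy$. These differ from $\int aQ$ and $\int h\vartheta$ by $o(1)\|\bu\|_t$. Inserting this in \eqref{Flow} proves the lemma.
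\end{proof}

\begin{lemma}[Energy--virial estimate]\label{virial}
Write \eqref{lin} with $f=g=0$ as $\bu_t=\mathcal L\bu$. Let $dF_\bu$ be the differential of $F(t,\cdot)$ at $\bu$. For symmetric $\bu\in H^\infty$,
\[
|(\pt_tF)(t,\bu)+dF_\bu(\mathcal L\bu)|\lesssim t^{-1}\|\bu\|_t^2.
\]
\end{lemma}

\begin{proof}
The quantity to be bounded is the derivative of $F$ along the flow. The first integral in $F$ is the Hamiltonian of this flow, so only its explicit dependence on $t$ contributes. Its derivative is $\int(\dot\omega+\pt_tn_*)|\varphi|^2+2m\re\bar\psi_t\varphi$.

For the second integral put $G=(\omega+n_*)\varphi+m\psi$. With summation over repeated indices,
\begin{align*}
\pt_t\im(\bar\varphi\pt_k\varphi)&=-2\pt_j\re(\pt_j\bar\varphi\pt_k\varphi)+\tfrac12\pt_k\Delta|\varphi|^2+\re(\bar G\pt_k\varphi-\bar\varphi\pt_kG),\\
\pt_t(mw_k)&=-\pt_j(w_jw_k)-\tfrac12\pt_k(m^2-|w|^2)-2m\pt_k\re\bar\psi\varphi.
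\end{align*}
The second identity uses that $w$ is a gradient. Integrate against $b_k$. The two terms containing $m\bar\psi\,b\cdot\nabla\varphi$ cancel, and we find
\begin{align*}
\frac{dF}{dt}={}&\int(\dot\omega+\T n_*)|\varphi|^2+2m\re(\overline{\T\psi}\,\varphi)-b_t\cdot(\im\bar\varphi\nabla\varphi+mw)+\tfrac12(\Delta\dv b)|\varphi|^2\\
&-\int\pt_jb_k\big(2\re\pt_j\bar\varphi\pt_k\varphi+w_jw_k\big)-\int\dv b\,\big(m\re\bar\psi\varphi+\tfrac12(m^2-|w|^2)\big).
\end{align*}
We have $|b_t|+|\nabla b|\lesssim t^{-1}$ and $|\nabla^3b|\lesssim t^{-3}\lesssim t^{-1}\ld^{-2}$. The other coefficients are bounded by Proposition \ref{approx} (ii) and (iv) with $p=\infty$.
\end{proof}

The conditions $\ell_1=\ell_2=0$ remove the phase and the position of the shell. The corresponding directions are
\[
Z_1=(i\psi,0,0),\qquad Z_2=\pt_t(\psi,n_*,V_*).
\]

\begin{lemma}[Almost null directions]\label{null}
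For symmetric $\bu$ we have $|dF_\bu(Z_1)|\lesssim\ld t^{-1}\|\bu\|_t$ and $|dF_\bu(Z_2)|\lesssim\ld^{-1}t^{-1}\|\bu\|_t$.
\end{lemma}

\begin{proof}
For $Z=(\varphi',m',w')$ we have $dF_\bu(Z)=2\langle G_1,\varphi\rangle+\langle G_2,m\rangle+\langle G_3,w\rangle$, where
\[
G_1=H\varphi'+m'\psi+i\big(b\cdot\nabla+\tfrac12\dv b\big)\varphi',\qquad G_2=m'+2\re\bar\psi\varphi'-b\cdot w',\qquad G_3=w'-m'b.
\]
Recall that $\|\varphi\|_2\leq\ld\|\bu\|_t$ and $H\psi=i\psi_t-\Err$.

For $Z_1$ we get $G_2=G_3=0$ and $G_1=-\T\psi-\frac12(\dv b)\psi-i\Err$. By Proposition \ref{approx} (iv), $\|G_1\|_2\lesssim t^{-1}$.

For $Z_2$ we differentiate $H\psi=i\psi_t-\Err$ in time and use \eqref{sound}. This gives
\[
G_1=i\T\psi_t+\tfrac i2(\dv b)\psi_t-\dot\omega\psi-\Err_t,\qquad G_2=\T(n_*+|\psi|^2),\qquad G_3=\T V_*+\frac{d-1}r|b|V_*.
\]
Hence $\ld\|G_1\|_2+\|G_2\|_2+\|G_3\|_2\lesssim\ld^{-1}t^{-1}$.
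\end{proof}

\subsection{Polynomial bounds for the linearized flow}

\begin{proposition}\label{poly}
For each even $k\geq0$ there is $C_k$ such that, for symmetric $\bu_0\in X^k$,
\[
\|S(t,s)\bu_0\|_{X^k}\leq s^{-C_k}\|\bu_0\|_{X^k},\qquad0<s\leq t\leq t_0.
\]
\end{proposition}

\begin{proof}
By density we may assume $\bu_0\in H^\infty$. Let $\bu(t)=S(t,s)\bu_0$.

\emph{Step 1: Modulation.} The triples $Z_1$ and $Z_2+\omega Z_1$ come from phase rotation and time translation. They solve \eqref{lin} with $g=0$, and with $f=i\Err$ and $f=\Err_t+i\omega\Err$ respectively. By Proposition \ref{approx} (iii),
\[
\ell_1(Z_1)=\|\psi\|_2^2\sim1,\qquad\ell_2(Z_1)=0,\qquad|\ell_2(Z_2)|\sim\ld^{-1}.
\]
So there is a unique smooth $\xi(t)\in\R^2$ such that
\[
\bu=\tilde\bu+\xi_1Z_1+\xi_2(Z_2+\omega Z_1),\qquad\ell_1(\tilde\bu)=\ell_2(\tilde\bu)=0.
\]
Define
\[
\mathcal N=F(t,\tilde\bu)+C_1\ld^{-2}\ell_0(\tilde\bu)^2+\ld^2|\xi|^2.
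\]
By Lemma \ref{coer}, $\mathcal N\sim\|\tilde\bu\|_t^2+\ld^2|\xi|^2$. In particular $t^C\|\bu\|_{X^0}\leq\mathcal N^{1/2}\leq t^{-C}\|\bu\|_{X^0}$ for some $C$. With $p_1=\dot\xi_1+\omega\dot\xi_2$ and $p_2=\dot\xi_2$, the triple $\tilde\bu=(\tilde\varphi,\tilde m,\tilde w)$ satisfies
\begin{equation}\label{mod}
\tilde\bu_t=\mathcal L\tilde\bu-p_1Z_1-p_2Z_2+(\varepsilon,0,0),\qquad\|\varepsilon\|_{H^1}=O(t^\infty)\mathcal N^{1/2}.
\end{equation}

Differentiating $\ell_2(\tilde\bu)=0$ gives
\[
p_2\,\ell_2(Z_2)=\int\tilde m\,\pt_t[\vartheta(y)]+\tilde w\cdot\nabla[\vartheta(y)]\,dx.
\]
Both derivatives of $\vartheta(y)$ are $O(1)$ in $L^2(\R^d)$, so $|p_2|\lesssim\ld\mathcal N^{1/2}$. Here it matters that $\ell_2$ involves only the sound field, which varies on the time scale $\ld$, while $\varphi$ varies on the time scale $\ld^2$.

Next, since $H$ is self-adjoint,
\[
\frac d{dt}\int\bar\psi\tilde\varphi=-i\int\tilde m|\psi|^2-ip_1\|\psi\|_2^2-p_2\int\bar\psi\psi_t+O(t^\infty)\mathcal N^{1/2}.
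\]
The imaginary part of the left side vanishes, and $\||\psi|^2\|_2+\|\psi_t\|_2\lesssim\ld^{-1}$. This bounds $p_1$. For the real part we use $\re\int\bar\psi\psi_t=\im\int\bar\psi\Err=O(t^\infty)$. Altogether,
\begin{equation}\label{pp}
|p_1|+|\dot\xi|\lesssim\ld^{-1}\mathcal N^{1/2},\qquad|p_2|\lesssim\ld\mathcal N^{1/2},\qquad\frac d{dt}\ell_0(\tilde\bu)=O(t^\infty)\mathcal N^{1/2}.
\end{equation}

\emph{Step 2: The case $k=0$.} By \eqref{mod}, \eqref{pp} and Lemmas \ref{virial} and \ref{null},
\[
\Big|\frac d{dt}F(t,\tilde\bu)\Big|\lesssim\frac{\mathcal N}t+\Big(|p_1|\frac\ld t+\frac{|p_2|}{\ld t}\Big)\mathcal N^{1/2}\lesssim\frac{\mathcal N}t.
\]
By \eqref{pp}, the other two terms of $\mathcal N$ obey the same bound. Hence $\mathcal N(t)\leq(t/s)^C\mathcal N(s)$, which proves the case $k=0$. Together with \eqref{nf}, \eqref{nfb} and Duhamel's formula, it shows that every smooth symmetric solution of the inhomogeneous system \eqref{lin} satisfies
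\begin{equation}\label{inh}
\sup_{[s,t_0]}\|\bu\|_{X^0}\leq s^{-C}\Big(\|\bu(s)\|_{X^0}+\sup_{[s,t_0]}[f,g]_0\Big).
\end{equation}

\emph{Step 3: Higher derivatives.} Let $k\geq2$ be even. The differential operator $J=(1-\Delta)^{k/2}$ preserves symmetry, and $J\bu$ solves \eqref{lin} with the commutators
\[
f=[J,n_*]\varphi+[J,\psi]m,\qquad g=-2\nabla\re\big([J,\bar\psi]\varphi\big)
\]
as sources. Each commutator is a differential operator of order $k-1$. The equations give $\|\varphi_t\|_{H^{k-2}}+\|m_t\|_{H^{k-2}}\leq t^{-C}\|\bu\|_{X^{k-1}}$. Hence $[f,g]_0\leq t^{-C}\|\bu\|_{X^{k-1}}$, and \eqref{inh} yields
\[
\sup_{[s,t_0]}\|\bu\|_{X^k}\leq s^{-C}\Big(\|\bu_0\|_{X^k}+\sup_{[s,t_0]}\|\bu\|_{X^{k-1}}\Big).
\]
By interpolation, $s^{-C}\|\bu\|_{X^{k-1}}\leq\frac12\|\bu\|_{X^k}+s^{-C'}\|\bu\|_{X^0}$. We absorb the first term and apply the case $k=0$ to the second.
\end{proof}

\subsection{Construction of the blow-up solution}
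We need one more standard fact, which does not use symmetry.

\begin{lemma}[Uniqueness and persistence of regularity]\label{pers}
Let $k>\frac d2+1$ be an integer. A solution of \eqref{zs}, \eqref{sound} in $L^\infty([t_1,t_2];X^k)$ is determined by its value at $t_1$. If this value lies in $X^{k+1}$, then the solution lies in $L^\infty([t_1,t_2];X^{k+1})$.
\end{lemma}

\begin{proof}
Let $(\delta E,\delta n,\delta V)$ be the difference of two such solutions, and put
\[
Y=\|\delta E\|_{H^{k-1}}+\|\pt_t\delta E\|_{H^{k-1}}+\|(\delta n,\delta V)\|_{H^k}.
\]
Since $H^{k-1}$ is an algebra, \eqref{zs} shows that $Y$ is comparable to the $X^k$ norm of the difference. Apply Duhamel's formula to \eqref{zs}, to \eqref{sound}, and to
\[
(i\pt_t+\Delta)E_t=nE_t-E\dv V.
\]
This gives $Y(t)\leq Y(t_1)+C\int_{t_1}^tY$, with $C$ depending only on the $L^\infty X^k$ norms of the two solutions. So $Y(t)\lesssim Y(t_1)$, and uniqueness follows. Applied to a solution and its spatial translates, the same estimate bounds the difference quotients in $X^k$. This proves the second claim.
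\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix an even $k>\frac d2+1$. For $K>0$ and $T\leq t_0$, let $\mathfrak B(k,K,T)$ be the set of symmetric $\bu\in C((0,T];X^k)$ such that $\varphi_t,m_t\in C((0,T];H^{k-1})$ and
\[
\|\bu\|_{\mathfrak B}:=\sup_{0<t\leq T}t^{-K}\big(\|\bu\|_{X^k}+\|\varphi_t\|_{H^{k-1}}+\|m_t\|_{H^{k-1}}\big)\leq1.
\]
For $\bu\in\mathfrak B$ define $f,g$ by \eqref{nl} and $f^\sharp,g^\sharp$ by \eqref{nf}. Put
\[
\Gamma\bu(t)=-(\Lambda f(t),0,0)+\int_0^tS(t,s)\big(-if^\sharp(s),0,g^\sharp(s)\big)\,ds.
\]
By the algebra property and Proposition \ref{approx} (i), we have $[f,g]_k\lesssim_Kt^{2K}$. Likewise, the sources of $\bu,\bu'\in\mathfrak B$ differ by $O(t^{2K}\|\bu-\bu'\|_{\mathfrak B})$ in this norm.

For large $K$ the integral converges, by \eqref{nfb} and Proposition \ref{poly}. Then $\Gamma\bu$ solves \eqref{lin} with the sources $f,g$, and its time derivatives can be read off from \eqref{lin}. We obtain a constant $C_k'$, independent of $K$, such that for $K>C_k'$,
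\[
\|\Gamma\bu\|_{\mathfrak B}\lesssim_KT^{K-C'_k},\qquad\|\Gamma\bu-\Gamma\bu'\|_{\mathfrak B}\lesssim_KT^{K-C'_k}\|\bu-\bu'\|_{\mathfrak B}.
\]
So $\Gamma$ is a contraction of $\mathfrak B(k,K,T)$ for all small $T$. Fix such $K$ and $T$, and let $\bu$ be the fixed point. Then \eqref{exact} solves \eqref{zs}, \eqref{sound} on $(0,T]$.

For each even $k'>k$, the same argument gives a fixed point in some $\mathfrak B(k',K',T')$ with $K'\geq K$ and $T'\leq T$. This set is contained in $\mathfrak B(k,K,T')$, so the new fixed point coincides with $\bu$ on $(0,T']$. By repeated use of Lemma \ref{pers}, the solution is bounded in $X^{k'}$ on $[T',T]$ as well. Since $k'$ is arbitrary, the equations show that $(E,n,V)\in C^\infty((0,T];H^\infty)$.

Finally, $\|\bu(t)\|_{X^k}\leq t^K$ and $X^k\subset L^\infty$. Hence the limits in Theorem \ref{main} follow from Proposition \ref{approx} (ii) and (iii). The mass is conserved and tends to $M$ as $t\downarrow0$, so it equals $M$.
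\end{proof}

\end{document}
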